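\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsfonts,times}
\usepackage[margin=1.1in]{geometry}

\def \RR {\mathbb R}
\def \EE {\mathbb E}
\def \PP {\mathbb P}
\def \eps {\varepsilon}
\def \vphi {\varphi}
\def \cA {\mathcal A}
\def \cD {\mathcal D}
\def \cW {\mathcal W}
\def \bT {\mathbf T}
\def \bK {\mathbf K}
\def \bL {\mathbf L}
\def \bM {\mathbf M}
\def \bN {\mathbf N}
\def \bU {\mathbf U}
\def \bv {\mathbf v}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\drift}{drift}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\begin{document}

\title{An entropic Berry-Esseen type inequality for marginals of convex bodies, in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X$ be an isotropic, log-concave random vector in $\RR^n$, and let $E$ be a random subspace of dimension $k$, where $1\le k\le n$. We prove that the relative entropy of the projection $P_EX$ with respect to the standard gaussian satisfies
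$$ \EE\, \cD(P_EX) \le C k^3/n^2. $$
If $X$ is symmetric, the bound improves to $C(k^2/n^2+k^4/n^3)$. Both bounds have the optimal order for all $k$ and $n$. Consequently, typical marginals are close to gaussian in total variation whenever $k=o(n^{2/3})$, or $k=o(n^{3/4})$ in the symmetric case, and neither range can be enlarged. We also show that Klartag's Berry-Esseen inequality for unconditional densities holds in relative entropy.
\end{abstract}

\section{Introduction}

Let $X=(X_1,\ldots,X_n)$ be a random vector in $\RR^n$. We work under two assumptions:
\begin{enumerate}
\item[(A)] $X$ is log-concave: it has a density whose logarithm is concave.
\item[(B)] $X$ is isotropic: $\EE X=0$ and $\Cov X=I$.
\end{enumerate}
The uniform distribution on any convex body satisfies both after an affine change of variables. For a random vector $Y$ with density $f$, write $h(Y)=-\int f\log f$ and
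$$ \cD(Y)=\tfrac12\log\det(2\pi e\Cov Y)-h(Y). $$
This is the relative entropy of $Y$ with respect to the gaussian with the same mean and covariance. If $Y$ is isotropic and $Z$ is a standard gaussian, then Pinsker's inequality gives
\begin{equation}\label{pinsker}
d_{TV}(Y,Z):=\sup_{A}|\PP(Y\in A)-\PP(Z\in A)|\le\sqrt{\cD(Y)/2}.
\end{equation}
We write $\kappa_m(Y)$ for the $m$-th cumulant tensor, $|\cdot|$ for the Hilbert-Schmidt norm, and $P_E$ for the orthogonal projection onto a subspace $E$. Our main result is the following.

\begin{theorem}\label{thm1}
Assume (A) and (B). Let $1\le k\le n$, and let $E$ be uniformly distributed among the $k$-dimensional subspaces of $\RR^n$. Then
\begin{equation}\label{main}
\EE\left|\,\cD(P_EX)-\frac1{12}|\kappa_3(P_EX)|^2\right|\le C\left(\frac{k^2}{n^2}+\frac{k^4}{n^3}\right).
\end{equation}
Moreover,
\begin{equation}\label{general}
\EE\,\cD(P_EX)\le C\,\frac{k^3}{n^2}.
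\end{equation}
If the third moments of $X$ vanish, for instance if its density is even, then
\begin{equation}\label{even}
\EE\,\cD(P_EX)\le C\left(\frac{k^2}{n^2}+\frac{k^4}{n^3}\right).
\end{equation}
Here the expectation is over $E$, and $C>0$ is a universal constant.
\end{theorem}

Call $X$ unconditional if its law is invariant under all changes of sign of the coordinates. In this case we obtain a bound in every fixed direction.

\begin{theorem}\label{thm2}
Assume (A) and (B), and that $X$ is unconditional. Then for every unit vector $\theta\in\RR^n$,
$$ \cD\Big(\sum_{i=1}^n\theta_iX_i\Big)\le C\Big(\sum_{i=1}^n\theta_i^4\Big)^2, $$
where $C>0$ is a universal constant.
\end{theorem}

These estimates are optimal up to the constant. Independent exponential coordinates give a matching lower bound in (\ref{general}) for all $k$ and $n$. The cube does the same for (\ref{even}) and for Theorem \ref{thm2}. By (\ref{pinsker}), most $k$-dimensional marginals are close to gaussian in total variation when $k=o(n^{2/3})$, and when $k=o(n^{3/4})$ in the even case. In the two examples, the total variation distance tends to one in probability as soon as $k/n^{2/3}\to\infty$ and $k/n^{3/4}\to\infty$, respectively. We verify these claims in Section \ref{sec_cum}.

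\medskip
These results belong to the central limit problem for convex bodies, which goes back to Anttila, Ball and Perissinaki \cite{abp} and to Brehm and Voigt, and was solved by Klartag \cite{clt}. For unconditional $X$, Klartag \cite{uncond} proved that the Kolmogorov distance between $\sum\theta_iX_i$ and the gaussian is at most $C\sum\theta_i^4$. A total variation version is mentioned in \cite{bcg}. Theorem \ref{thm2} implies both, by (\ref{pinsker}). For a random direction and without unconditionality, Bobkov, Chistyakov and G\"otze \cite{bcg} reached the rate $1/n$ up to logarithmic factors. The exact rate $1/n$ was recently obtained by Hu \cite{hu} in the distance $W_1$, and by Klartag \cite{revisit} in the Kolmogorov distance and in $L^2$. The case $k=1$ of (\ref{general}) gives the Kolmogorov and $W_1$ bounds, by the inequalities of Pinsker and Talagrand.

Much less was known when $k$ grows with $n$. Klartag \cite{power} proved gaussian approximation in total variation for $k\le n^{c}$, with a small exponent $c>0$, and Eldan and Klartag \cite{ek} proved pointwise estimates in a similar range. See also Meckes \cite{meckes} for bodies with symmetries, and Reeves \cite{reeves} for entropy bounds on projections with added noise. To our knowledge, the correct exponents had not been determined. At the other end, the case $k=n$ of (\ref{general}) is the slicing theorem, which is one of our tools.

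\medskip
The arguments of \cite{hu, revisit} compute an $L^2$-distance by averaging over the sphere. We instead follow the entropy of a fixed marginal along Eldan's stochastic localization \cite{eldan}. Its derivative involves a conditional expectation, of which we only need a \emph{lower} bound. A cubic test polynomial provides one, so no smoothness of the marginal density is required. The remaining error is an expression in cumulants, which we average over $E$ and integrate over time. Localization was applied to the entropic central limit theorem for independent summands in \cite{emz}, and to cumulants in \cite{bkl}. The term $|\kappa_3|^2/12$ is familiar from the entropic Edgeworth expansion for such sums \cite{bcg_ent}.

We rely on the following three results, valid for any log-concave $X$ in $\RR^n$. The first is the Kannan-Lov\'asz-Simonovits conjecture. It was proved by Bizeul, Klartag and Lehec \cite{bkl}, using a criterion of Song and Zhang; see also \cite{bk}. For locally Lipschitz $F$,
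\begin{equation}\label{kls}
\Var F(X)\le C\,\|\Cov X\|\cdot\EE|\nabla F(X)|^2 .
\end{equation}
The second is the slicing theorem of Klartag and Lehec \cite{slicing}, which is the upper bound in
\begin{equation}\label{slice}
c^n\le \sup f\cdot\sqrt{\det\Cov X}\le C^n .
\end{equation}
Here $f$ is the density of $X$, and the lower bound is elementary. In particular, $\cD(X)\le Cn$. The third is due to Courtade, Fathi and Pananjady \cite{cfp}, combined with (\ref{kls}). If $X^{(1)},\ldots,X^{(m)}$ are independent copies of an isotropic $X$, then the quadratic Wasserstein distance satisfies
\begin{equation}\label{cfp}
W_2^2\big(m^{-1/2}\textstyle\sum_jX^{(j)},\,Z\big)\le Cn/m .
\end{equation}

Theorem \ref{thm1} is proved in Sections \ref{sec_cum}--\ref{sec_random}. Section \ref{sec_uncond}, which can be read independently, contains the proof of Theorem \ref{thm2}. We do not know whether Theorem \ref{thm2} extends to fixed subspaces of higher dimension, in the form $\cD(P_EX)\le C\sum_{i,j}(P_E)_{ij}^4$.

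\medskip
Throughout, $c$ and $C$ denote positive universal constants that may vary between occurrences, and $Z$ is a standard gaussian vector independent of everything else. For a matrix $A$ we write $\|A\|$ for the operator norm and $\|A\|_4=|AA^t|^{1/2}$ for the Schatten $4$-norm, so that $|AB|\le\|A\|_4\|B\|_4$. For a symmetric tensor $B$, we write $B[v]$ for the contraction of one index with a vector $v$, and $B[W]$ for the contraction of two indices with a matrix $W$. We use freely that linear images and convolutions of log-concave measures are log-concave. We also use the Brascamp-Lieb bound: a log-concave function multiplied by $e^{-\langle\Lambda x,x\rangle/2}$ has covariance at most $\Lambda^{-1}$.

\section{Cumulants of log-concave vectors}\label{sec_cum}

Splitting the indices of a tensor into two non-empty groups turns it into a matrix, called a flattening. We call a tensor \emph{tame} if all of its flattenings have operator norm at most a universal constant. A tame tensor over $\RR^n$ satisfies $|B|^2\le Cn$. It remains tame when matrices of norm at most one are applied to its indices.

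Contracting one or more indices of a tame tensor with indices of a second tame tensor gives a tame tensor, provided that each retains a free index. Indeed, given a flattening of the result, we may label the two tensors so that $B$ has a free index among the rows and $B'$ has one among the columns. The flattening is then a product $(B\otimes I)(I\otimes B')$ of bounded operators.

The Appell tensors $\cA_m=\cA_m(X)$ of a log-concave vector $X$ are defined by
$$ \frac{e^{z\cdot X}}{\EE e^{z\cdot X}}=\sum_{m\ge0}\frac{\langle\cA_m,z^{\otimes m}\rangle}{m!}. $$
They have mean zero for $m\ge1$. For a random variable $F$, the tensor $\EE F\cA_m$ is the joint cumulant of $F$ and $m$ copies of $X$. Multiplying two generating functions and taking expectations gives
\begin{equation}\label{product}
\EE\,\cA_p\otimes\cA_q=\sum_\pi\ \bigotimes_{J\in\pi}\kappa_{\#J}(X).
\end{equation}
Here $\pi$ runs over the partitions of the $p+q$ indices in which every block meets both the first $p$ indices and the last $q$. Estimates like the next one, with precise dependence on $m$, are central to \cite{bk, bkl}.

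\begin{lemma}\label{lem_tame}
Let $X$ be log-concave with $\Cov X\le I$, and let $m\le6$. Then for any tensor $B$ and random variable $F$,
$$ \EE\langle B,\cA_m\rangle^2\le C|B|^2,\qquad |\EE F\cA_m|^2\le C\,\EE F^2. $$
Moreover, $\kappa_m(X)$ is tame for $m\ge2$.
\end{lemma}

\emph{Proof:} We may assume that $B$ is symmetric. The $i$-th partial derivative of the polynomial $\langle B,\cA_m\rangle$ is $m\langle B[e_i],\cA_{m-1}\rangle$. The first bound thus follows from (\ref{kls}) by induction, and the second is its dual. Hence the left-hand side of (\ref{product}) is a bounded operator. The right-hand side is a flattening of $\kappa_{p+q}$ plus tensor products of flattenings of lower cumulants, so tameness follows by induction. \hfill$\square$

\medskip
For an isotropic, log-concave $Y$ in $\RR^k$, let $T=\kappa_3(Y)$, and let $\bT$ be its $k^2\times k$ flattening. Set
$$ \Psi(Y)=\cD(Y)-\frac{|T|^2}{12},\qquad \alpha(Y)=|\kappa_4(Y)|+|\kappa_5(Y)|+|\kappa_6(Y)|+\|\bT\|_4^2 . $$
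We extend $\Psi$ to non-isotropic $Y$ by affine invariance. By (\ref{slice}) and Lemma \ref{lem_tame},
\begin{equation}\label{trivial}
\cD(Y)+|T|^2\le Ck .
\end{equation}

\begin{lemma}\label{lem_lower}
Let $Y$ be isotropic and log-concave, and write $\kappa_m=\kappa_m(Y)$. Then,
\begin{enumerate}
\item[(i)] $\cD(Y)\ge c|\kappa_m|^2$ for $m=3,4$, and $\Psi(Y)\ge-\alpha(Y)^2$.
\item[(ii)] $d_{TV}(Y,Z)\ge1-C/|\kappa_m|^2$ for $m=3$, and also for $m=4$ if $\kappa_3=0$.
\end{enumerate}
\end{lemma}

\emph{Proof:} The vector $Y^{(s)}=e^{-s}Y+\sqrt{1-e^{-2s}}Z$ is isotropic and log-concave, with cumulants $e^{-ms}\kappa_m$ for $m\ge3$. By de Bruijn's identity, $\cD(Y)=\int_0^\infty I_s\,ds$, where $I_s$ is the Fisher information of $Y^{(s)}$ relative to the gaussian. For any polynomial vector field $u$, evaluated at $Y^{(s)}$,
$$ I_s\ge2\,\EE\big(Y^{(s)}\cdot u-\mathrm{div}\,u\big)-\EE|u|^2 . $$
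Take $u_a=\lambda e^{-ms}\langle\kappa_m[e_a],\cA_{m-1}(Y^{(s)})\rangle$. Then $\EE\,\mathrm{div}\,u=0$, and Lemma \ref{lem_tame} gives $I_s\ge(2\lambda-C\lambda^2)e^{-2ms}|\kappa_m|^2$. A small $\lambda$ yields the first claim. For $m=3$ and $\lambda=1/2$, formula (\ref{product}) gives more precisely
$$ I_s\ge\tfrac12e^{-6s}|T|^2-\tfrac14e^{-10s}\langle\kappa_4,\bT\bT^t\rangle . $$
Integrating, we get $\Psi(Y)\ge-|\kappa_4|\,\|\bT\|_4^2/40$, and (i) follows.

In the cases listed in (ii), the Hermite tensor $H_m$ satisfies $H_m(Y)=\cA_m(Y)+\kappa_m$. The polynomial $\langle\kappa_m,H_m\rangle$ therefore has mean $|\kappa_m|^2$ at $Y$, mean zero at $Z$, and variance at most $C|\kappa_m|^2$ at both. Now apply Chebyshev's inequality. \hfill$\square$

\medskip
We can now verify the optimality claims. Write $P=P_E$. If $X$ is uniform in the cube $[-\sqrt3,\sqrt3]^n$, then $\kappa_4(X)=-\frac65\sum e_i^{\otimes4}$. Since $\sum P_{ii}=\sum P_{ij}^2=k$, for every subspace $E$ we have
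$$ |\kappa_4(PX)|^2=\frac{36}{25}\sum_{i,j}P_{ij}^4\ge\max\left\{\frac{k^2}{n^2},\frac{k^4}{n^3}\right\}. $$
When $E=\RR\theta$, the sum equals $(\sum\theta_i^4)^2$.

If the $X_i$ are independent, centered exponential variables, then $|\kappa_3(PX)|^2=4\sum_{i,j}P_{ij}^3$. The diagonal part of this sum is $d=\sum P_{ii}^3\ge k^3/n^2$. Conjugating $P$ by a diagonal matrix of random signs preserves its law. With respect to these signs, the off-diagonal part has mean zero and variance at most $2\sum P_{ij}^6\le2\sum P_{ii}^2P_{ij}^2=2d$. Hence $|\kappa_3(PX)|^2$ has mean at least $4k^3/n^2$, and it is at least $2k^3/n^2$ with probability at least $1-8n^2/k^3$. In both examples, Lemma \ref{lem_lower} gives the claims of the introduction.

\section{Entropy and stochastic localization}\label{sec_loc}

Let $\mu$ be a compactly supported, log-concave probability measure on $\RR^n$, and let $(\cW_s)$ be a Brownian motion in $\RR^n$. A stochastic localization of $\mu$ is a family of random probability measures $\mu_s=p_s\mu$ with $p_0=1$ and
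$$ dp_s(x)=p_s(x)\,\langle R_s(x-\bar x_s),d\cW_s\rangle . $$
Here $\bar x_s$ is the barycenter of $\mu_s$, and $R_s$ is an adapted, piecewise continuous, positive definite matrix. The function $\log p_s$ equals $-\frac12\int_0^s|R_ux|^2du$ plus an affine function, so $\mu_s$ is log-concave. See \cite{eldan, notes} for background. We write $\EE_s$ for integration with respect to $\mu_s$.

When $X$ has law $\mu_s$, set
$$ \hat X=R_s(X-\bar x_s),\qquad \hat A=\Cov\hat X,\qquad \tilde X=\hat A^{-1/2}\hat X . $$
\emph{We assume that $\hat A\le I$ at all times.} The cumulants $\hat\kappa_m$ of $\hat X$ and $\tilde\kappa_m$ of $\tilde X$ are then tame. Let $\kappa'_m$ be obtained from $\tilde\kappa_m$ by applying $\hat A$ to its last index. We shall need five tame tensors, each with $4$ or $6$ indices:
$$ B_1=\tilde\kappa_3\cdot\tilde\kappa_3,\quad B_2=\tilde\kappa_4\cdot\tilde\kappa_4,\quad B_3=\tilde\kappa_4:\tilde\kappa_4,\quad B_4=\kappa_4',\quad B_5=\kappa_3'\cdot\kappa_3' . $$
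A dot contracts the first index of each factor, and a colon contracts the first two.

Fix a $k\times n$ matrix $G$ of rank $k$, and let $Y_s$ be an isotropic affine image of $GX$ under $\mu_s$. Then $Y_s=Q\tilde X$ for a $k\times n$ matrix $Q$ with orthonormal rows. Set
$$ \alpha_s=\alpha(Y_s),\qquad \beta_s=\sum_{j=1}^5|Q^{\otimes}B_j|, $$
where $Q^\otimes$ applies $Q$ to every index. This section is devoted to the following inequality.

\begin{lemma}\label{lem_drift}
For every $s>0$,
$$ \Psi(Y_0)\le\EE\,\cD(\mu_s)+C\int_0^s\EE[\alpha_u\beta_u]\,du . $$
\end{lemma}

\emph{Proof:} We show that the drift of $\Psi(Y_s)$ is at least $-C\alpha_s\beta_s$. Since $\mu$ has compact support, the uses of It\^o's formula and Fubini's theorem below are valid up to stopping times that keep $R_s$ and $\Cov(\mu_s)^{-1}$ bounded. These stopping times can be removed, since $\Psi$ is bounded by (\ref{trivial}). The lemma then follows from $\Psi(Y_s)\le\cD(Y_s)\le\cD(\mu_s)$, the last step being the monotonicity of relative entropy under mappings.

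\medskip
{\bf Step 1: the drift.} Fix a time $s$. By affine invariance, we may normalize $Y=GX$ so that it is isotropic at this time. Write $\kappa_m=\kappa_m(Y)$ and $T=\kappa_3$. Every drift below is a sum over $i=1,\ldots,n$ of terms that involve a single coordinate $\xi=\hat X_i$. We suppress the index $i$ and the summation. Set
$$ v=\EE_s\xi Y,\qquad K=\EE_s\xi\cA_2(Y),\qquad L=\EE_s\xi\cA_3(Y),\qquad m(Y)=\EE_s[\xi\,|\,Y]. $$
The density $f$ of $Y$ satisfies $df=fm\,d\cW$, so the drift of $\int f\log f$ is $\frac12\EE_sm^2$. Apply It\^o's formula to $\log\EE_se^{z\cdot Y}$ and compare coefficients in $z$. With $S=\Cov Y$, this gives
$$ dS=K\,d\cW-vv^t\,ds,\qquad dT_{abc}=L_{abc}\,d\cW-(v_aK_{bc}+v_bK_{ac}+v_cK_{ab})\,ds . $$
At $S=I$ we therefore have $dS^{-1}=-K\,d\cW+(vv^t+K^2)ds$, and the drift of $\frac12\log\det S$ is $-\frac12|v|^2-\frac14|K|^2$. Denote
$$ U(K)_{abc}=\sum_e(K_{ae}T_{ebc}+K_{be}T_{eac}+K_{ce}T_{eab}),\qquad \delta=\sum T_{abc}K_{aa'}K_{bb'}T_{a'b'c}, $$
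$$ M=L-U(K),\qquad N=K-T[v]. $$
Let $KT$ denote $K$ applied to one index of $T$, so that $|U(K)|^2=3|KT|^2+6\delta$. The drift of $\langle T,(S^{-1})^{\otimes3}T\rangle$ is
\begin{align*}
&|L|^2-6\langle T[v],K\rangle+3|T[v]|^2+3|KT|^2+3\delta-2\langle L,U(K)\rangle\\
&\qquad=|M|^2+3|N|^2-3|K|^2-3\delta .
\end{align*}
Combining the three drifts, we obtain
\begin{equation}\label{drift}
2\drift\Psi=\EE_s(m-v\cdot Y)^2-\tfrac12|N|^2-\tfrac16|M|^2+\tfrac12\delta .
\end{equation}

\medskip
{\bf Step 2: a test polynomial.} Let $\phi=\frac12\langle N,\cA_2(Y)\rangle+\frac16\langle M,\cA_3(Y)\rangle$. Then
$$ \EE_s(m-v\cdot Y)^2\ge2\,\EE_s(\xi-v\cdot Y)\phi-\EE_s\phi^2=|N|^2+\tfrac13\langle M,L-\kappa_4[v]\rangle-\EE_s\phi^2 . $$
By (\ref{product}),
\begin{align*}
\EE_s\langle N,\cA_2\rangle^2&=2|N|^2+\langle\kappa_4,N\otimes N\rangle,\\
\EE_s\langle N,\cA_2\rangle\langle M,\cA_3\rangle&=2\langle M,U(N)\rangle+\langle\kappa_5,N\otimes M\rangle,\\
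\EE_s\langle M,\cA_3\rangle^2&=6|M|^2+9\gamma_1+9\gamma_2+\langle\kappa_6,M\otimes M\rangle,
\end{align*}
where $\gamma_1=\sum_a\langle\kappa_4,M[e_a]\otimes M[e_a]\rangle$ and $\gamma_2=\sum M_{abc}M_{a'b'c'}T_{aba'}T_{cb'c'}$. Substitute these into (\ref{drift}), and use $L-U(N)=M+U(T[v])$. The terms $|N|^2$ and $|M|^2$ cancel, leaving
\begin{align}\label{remainder}
-2\drift\Psi\le{}&\tfrac13\langle M,\kappa_4[v]-U(T[v])\rangle+\tfrac14\langle\kappa_4,N\otimes N\rangle+\tfrac16\langle\kappa_5,N\otimes M\rangle\\
&+\tfrac1{36}\langle\kappa_6,M\otimes M\rangle+\tfrac14\gamma_1+\tfrac14\gamma_2-\tfrac12\delta .\nonumber
\end{align}

\medskip
{\bf Step 3: the remainder.} We now restore the index $i$. Let $\bv,\bK,\bL,\bU,\bM,\bN$ be the matrices whose $i$-th columns are $v,K,L,U(K),M,N$. Let $\bL_*,\bU_*,\bM_*$ be the flattenings of $\bL,\bU,\bM$ with rows $(b,c)$ and columns $(a,i)$. Put $\tau=\|\bT\|_4^2=|\bT\bT^t|$. Sum the seven terms of (\ref{remainder}) over $i$ and omit the numerical coefficients. By Cauchy-Schwarz, their absolute values are at most
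$$ (|\kappa_4|+3\tau)|\bM\bv^t|,\quad |\kappa_4|\|\bN\|_4^2,\quad |\kappa_5|\|\bN\|_4\|\bM\|_4,\quad |\kappa_6|\|\bM\|_4^2, $$
$$ |\kappa_4|\|\bM_*\|_4^2,\quad |\bM_*^t\bT|^2\le\tau\|\bM_*\|_4^2,\quad \tau\|\bK\|_4^2, $$
respectively. It therefore suffices to show that
\begin{equation}\label{goal}
\|\bK\|_4^2+\|\bN\|_4^2+\|\bM\|_4^2+\|\bM_*\|_4^2+|\bM\bv^t|\le C\beta_s .
\end{equation}

Each of $\bT,\bK,\bL,\bL_*$ is a flattening of $\tilde\kappa_3$ or $\tilde\kappa_4$, with $Q$ applied to the row indices and matrices of norm at most one applied to the column indices. Removing the latter can only increase the Schatten norm. Hence
\begin{equation}\label{schatten}
\|\bT\|_4^2,\ \|\bK\|_4^2\le|Q^\otimes B_1|,\qquad\|\bL\|_4^2\le|Q^\otimes B_2|,\qquad\|\bL_*\|_4^2\le|Q^\otimes B_3| .
\end{equation}
Since $\bv=Q\hat A^{1/2}$ has norm at most one, this also bounds $\bN=\bK-\bT\bv$. Each of the three summands of $\bU$ equals $(I\otimes\bT)\bK$ up to a permutation of rows. Thus $\|\bU\|_4\le C\|\bK\|_4$, which bounds $\bM=\bL-\bU$.

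The first summand of $\bU_*$ is $\bT$ times a flattening of the tame tensor $\bK$, so its Schatten norm is at most $C\|\bT\|_4$. The other two have the form $V_{bc,ai}=\sum_e\bK_{be,i}T_{eac}$, up to exchanging $b$ and $c$. For these,
$$ (VV^t)_{bc,b'c'}=\sum_{e,e'}(\bK\bK^t)_{be,b'e'}\,(\bT\bT^t)_{ec,e'c'} . $$
The tensor $\bT\bT^t$ is tame, so $|VV^t|\le C|\bK\bK^t|$. This bounds $\bM_*$.

Finally, $\bL\bv^t=Q^\otimes B_4$. Each summand of $\bU\bv^t$ is a rearrangement of $\mathbf R\bT^t$, where $\mathbf R_{ad,e}=(\bK\bv^t)_{ae,d}$ is a flattening of $Q^\otimes\kappa_3'$. As in (\ref{schatten}), $\|\mathbf R\|_4^2\le|Q^\otimes B_5|$. Hence $|\bM\bv^t|\le C\beta_s$, and (\ref{goal}) is proven. \hfill$\square$

\section{Convolution with a small gaussian}\label{sec_smooth}

The two lemmas of this section will make the integral in Lemma \ref{lem_drift} converge. For a random vector $Y$ with density $f$, let $J(Y)=\int\nabla f\,\nabla f^t/f$ be its Fisher information matrix. Adding an independent vector decreases this matrix. In particular, $J(X+\sqrt\sigma Z)\le I/\sigma$.

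\begin{lemma}\label{lem_fisher}
Let $X$ be log-concave in $\RR^n$ with $A=\Cov X\le I$. Then for $0<\sigma\le1$,
$$ \sigma\Tr J(X+\sqrt\sigma Z)\le C\sigma^{1/8}\sqrt n\,|A^{-1}| . $$
\end{lemma}

\emph{Proof:} Suppose first that $X$ is isotropic, and write $X_\sigma=X+\sqrt\sigma Z$. Let $N$ be the isotropically normalized sum of $m$ further independent copies of $X_\sigma$. A convex combination of copies of a log-concave vector with density $e^{-V}$ has entropy at most that of the vector (cf. \cite{cz}). Indeed, its entropy is at most its expectation of $V$, and $V$ is convex. After scaling, this gives
$$ h(X_\sigma+\sqrt\sigma N)\le h(X_\sigma)+n\log(1+\sqrt{m\sigma}). $$
Let $g$ be the density of $X_\sigma+\sqrt\sigma N$. It is a gaussian convolution, so $-\nabla^2\log g\le I/\sigma$ and $\int|\nabla g|^2/g\le n/\sigma$. Couple $N$ optimally with a standard gaussian $Z'$, independently of $X_\sigma$. As in \cite{pw}, Taylor's theorem gives
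$$ h(X_{2\sigma})\le-\EE\log g(X_\sigma+\sqrt\sigma Z')\le h(X_\sigma+\sqrt\sigma N)+\sqrt n\,W_2(N,Z')+\tfrac12W_2^2(N,Z'). $$
By de Bruijn's identity and (\ref{cfp}),
$$ \tfrac\sigma2\Tr J(X_{2\sigma})\le h(X_{2\sigma})-h(X_\sigma)\le Cn\big(\sqrt{m\sigma}+m^{-1/2}\big). $$
Choosing $m=\lceil\sigma^{-1/2}\rceil$, we conclude that $\sigma\Tr J(X_\sigma)\le Cn\sigma^{1/4}$.

In general, let $\tilde J=J(A^{-1/2}X+\sqrt\sigma Z)$. Since $A\le I$, we have $J(X+\sqrt\sigma Z)\le A^{-1/2}\tilde JA^{-1/2}$. Since $\sigma\tilde J\le I$, the isotropic case gives $|\sigma\tilde J|^2\le Cn\sigma^{1/4}$. The lemma follows by Cauchy-Schwarz. \hfill$\square$

\begin{lemma}\label{lem_post}
Let $X$ be log-concave, and let $J=J(X+Z/\sqrt2)$. Let $\kappa_m$ be the cumulants of the conditional law of $X$ given $y=X+Z$. Then for $3\le m\le6$ and any symmetric matrix $W$,
$$ \EE\Tr(I-\kappa_2)\le\Tr J,\qquad\EE|\kappa_m|^2\le C\Tr J,\qquad\EE|\kappa_m[W]|^2\le C\Tr(W^2J). $$
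\end{lemma}

\emph{Proof:} Let $f=e^{-V}$ be the density of $y$. The conditional laws form an exponential family in $y$, so $\kappa_2=I-\nabla^2V$ and $\kappa_m=-\nabla^mV$ for $m\ge3$. They are log-concave with covariance at most $I$. Hence $\nabla^mV$ is tame for $2\le m\le6$.

Split the gaussian into two independent halves, and write $y=y'+Z'/\sqrt2$. Let $\rho$ be the gradient of the logarithm of the density of $y'$, evaluated at $y'$. Then $\EE\rho\rho^t=J$. Differentiating the convolution gives
\begin{equation}\label{scores}
-\nabla V=\EE[\rho\,|\,y],\qquad\frac{\langle W,\nabla^2f\rangle}{f}=2\,\EE\big[\langle W\rho,y'-y\rangle\,\big|\,y\big].
\end{equation}
The conditional laws of $y'$ given $y$ form an exponential family with parameter $2y$. They are log-concave with covariance at most $I/2$. By Lemma \ref{lem_tame}, for any function $F$ of $y'$ and $0\le j\le5$,
\begin{equation}\label{smooth}
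\big|\nabla_y^j\,\EE[F\,|\,y]\big|^2\le C\,\EE[F^2\,|\,y].
\end{equation}
Taking for $F$ the coordinates of $W\rho$, we get
\begin{equation}\label{first}
\EE|\nabla^j(W\nabla V)|^2\le C\Tr(W^2J).
\end{equation}
The case $W=I$ is the second claim. The first claim holds because $\EE\Delta V=\EE|\nabla V|^2\le\EE|\rho|^2$.

For the third claim, differentiate $m-2$ times the identity
$$ \langle W,\nabla^2V\rangle=\langle W\nabla V,\nabla V\rangle-\langle W,\nabla^2f\rangle/f . $$
The first term on the right yields tensors $\sum_i\nabla^p(W\nabla V)_i\otimes\nabla^q\partial_iV$, and by the symmetry of $W$ we may take $q\ge1$. By tameness, such a tensor has norm at most $C|\nabla^p(W\nabla V)|$, so (\ref{first}) applies.

For the second term we use (\ref{scores}). When a derivative falls on the explicit $y$ in $\langle W\rho,y'-y\rangle$, the result is again controlled by (\ref{first}). Otherwise we apply (\ref{smooth}) with this $y$ frozen, and use $\EE\langle W\rho,y'-y\rangle^2=\frac12\Tr(W^2J)$. \hfill$\square$

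\section{A localization in two stages}\label{sec_stages}

Let $\mu$ be isotropic, log-concave and compactly supported. We now specify the process of Section \ref{sec_loc}. Write $A_s=\Cov(\mu_s)$.

For $s\le1$ we take $R_s=A_s^{-1/2}$, which is Eldan's original choice \cite{eldan}. Then $\hat A=I$, and we set $\Sigma=A_s$. For $s>1$ we set
$$ \Lambda=\int_0^1A_u^{-1}du,\qquad t=e^{s-1},\qquad R_s=(t\Lambda)^{1/2},\qquad\Sigma=\Lambda^{-1}. $$
The quadratic part of $\log p_s$ is then $-t\langle\Lambda x,x\rangle/2$, so $\hat A\le I$, as required. In both stages, $X-\bar x_s$ is a scalar multiple of $\Sigma^{1/2}\hat X$.

The second stage has the following standard description (see, e.g., \cite{notes}). Condition on the first stage, and let $X^0$ have the law of $\Lambda^{1/2}X$ under $\mu_1$. Then the law of $\Lambda^{1/2}X$ under $\mu_s$ is distributed as the conditional law of $X^0$ given
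\begin{equation}\label{channel}
y=X^0+\sqrt\sigma Z,\qquad\text{where }\sigma=1/(t-1).
\end{equation}

At each time $s$, define
\begin{align*}
w&=\max\left\{1,\ \Big(\frac{\Tr\Sigma^{100}}{n}\Big)^{1/100},\ \det(\Sigma\hat A)^{-1/n}\right\},\\
\eta&=\frac1n\left(\Tr(I-\hat A)+\sum_{m=3}^6|\hat\kappa_m|^2+|\hat\kappa_3[\Sigma]|^2+|\hat\kappa_4[\Sigma]|^2\right).
\end{align*}
By tameness, $\eta\le Cw^2$.

\begin{lemma}\label{lem_stages}
Let $q\ge1$ and $n\ge n_0(q)$. Then for all $s\ge0$,
$$ \EE w^q\le C_q\qquad\text{and}\qquad\EE\eta\le Ce^{-cs}. $$
Moreover, $\EE\,\cD(\mu_s)\to0$ as $s\to\infty$.
\end{lemma}

\emph{Proof:} In the first stage, $dA=A^{1/2}\tilde\kappa_3[d\cW]A^{1/2}-A\,ds$. Let $\lambda_i$ and $u_i$ be the eigenvalues and eigenvectors of $A$. For any integer $p$, positive or negative, the drift of $\Tr A^p$ is
$$ -p\Tr A^p+\frac p2\sum_{i,j}\frac{\lambda_i^{p-1}-\lambda_j^{p-1}}{\lambda_i-\lambda_j}\lambda_i\lambda_j\,\big|\tilde\kappa_3[u_i][u_j]\big|^2 , $$
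with the usual convention when $\lambda_i=\lambda_j$. The coefficient of $|\tilde\kappa_3[u_i][u_j]|^2$ is at most $C_p(\lambda_i^p+\lambda_j^p)$ in absolute value. By tameness, the drift is at most $C_p\Tr A^p$. Gronwall's inequality gives $\EE\Tr A_s^p\le C_pn$ for $s\le1$. By the convexity of $A\mapsto\Tr A^p$, also $\EE\Tr\Lambda^p\le C_pn$. Jensen's inequality now bounds all moments of $\Tr\Sigma^p/n$ in both stages. This includes $\det\Sigma^{-1/n}\le\Tr\Sigma^{-1}/n$, so the bound on $w$ is proven for $s\le1$.

Let $A^0=\Cov X^0=\Lambda^{1/2}A_1\Lambda^{1/2}\le I$, and let $\omega=|(A^0)^{-1}|/\sqrt n$. By H\"older's inequality, all moments of $\omega$ are bounded. Also, $\det(A^0)^{-1/n}\le\omega$.

Now let $s>1$, and condition on the first stage. Let $f^0$ and $f$ be the densities of $X^0$ and of $y$ in (\ref{channel}). The conditional law of $X^0$ given $y$ has covariance $\hat A/t$, and its density is at most $\sigma^{-n/2}\sup f^0/f(y)$. Since $t\sigma=1+\sigma$, the two sides of (\ref{slice}) give
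$$ \det\hat A^{-1/n}\le C\omega\,(1+\sigma)^{-1}f(y)^{-2/n}. $$
By log-concavity, $\sqrt{f(x)f(x_0)}\le f((x+x_0)/2)$. Therefore
$$ \EE f(y)^{-1/2}=\int\sqrt f\le2^n(\sup f)^{-1/2}\le C^n(1+\sigma)^{n/4}. $$
By Jensen's inequality, the conditional expectation of $\det\hat A^{-q/n}$ is at most $(C\omega)^q$ for $q\le n/4$. This completes the bound on $w$.

Since $\eta\le Cw^2$, it suffices to bound $\EE\eta$ when $\sigma\le1$. Apply Lemma \ref{lem_post} to $X^0/\sqrt\sigma$. In its notation, $\hat\kappa_m=(1+\sigma)^{m/2}\kappa_m$, and in particular $\hat A\ge\kappa_2$. The matrix $J$ satisfies $J\le2I$, and Lemma \ref{lem_fisher} gives $\Tr J\le Cn\omega\sigma^{1/8}$. Also, $\Tr(\Sigma^2J)\le(2\Tr\Sigma^4\cdot\Tr J)^{1/2}$. Averaging over the first stage, we obtain $\EE\eta\le C\sigma^{1/16}\le Ce^{-cs}$.

Finally, the conditional covariance of $X^0$ given $y$ is at most $\sigma I$. Thus, given the first stage, the expectation of $\cD(\mu_s)$ is at most
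$$ h(\sqrt\sigma Z)-h(X^0\,|\,y)=h(y)-h(X^0)=\frac12\int_0^\sigma\Tr J(X^0+\sqrt rZ)\,dr\le Cn\omega\sigma^{1/8}. $$
The expectation of the right-hand side tends to zero as $s\to\infty$. \hfill$\square$

\section{Random subspaces}\label{sec_random}

From now on, $G$ is a $k\times n$ matrix of independent centered gaussians of variance $1/n$. Its row space is a uniformly distributed subspace $E$. Write
$$ \Delta=\frac{k^2}{n^2}+\frac{k^4}{n^3}. $$
Let $B$ be a tensor with $r\le6$ indices. For a collection $\pi$ of $j\ge0$ disjoint pairs of indices, let $\Tr_\pi B$ be the tensor obtained by contracting each pair. By Wick's formula, $G^\otimes B$ is a sum over $\pi$ of terms of the following form: $n^{-j}I_k^{\otimes j}$, tensored with the Wick-ordered power of $G$ of degree $r-2j$ applied to $\Tr_\pi B$. The latter factor has mean square at most $(r-2j)!\,(k/n)^{r-2j}|\Tr_\pi B|^2$. Hence
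\begin{equation}\label{wick}
\EE|G^\otimes B|^2\le C\sum_\pi\frac{k^{r-j}}{n^r}|\Tr_\pi B|^2 .
\end{equation}

\begin{lemma}\label{lem_avg}
Let $B$ be a tame tensor over $\RR^n$ with $r\in\{4,5,6\}$ indices. Let $\Gamma$ be an $n\times n$ matrix, and suppose that $W=\Gamma^t\Gamma$ satisfies $\Tr W^{100}\le nw^{100}$. Then
$$ \EE|(G\Gamma)^\otimes B|^2\le C\Delta\left[w^r\Big(\frac{|B|^2}{n}\Big)^{1/4}+\chi\right]\le C'\Delta w^r . $$
Here $\chi=0$ unless $r=4$ and $k\le n^{3/4}$. In that case, $\chi=n^{-2}\sum_\pi\langle B,W\otimes W\rangle_\pi^2$, where the sum is over the three pairings of the indices of $B$.
\end{lemma}

\emph{Proof:} We apply (\ref{wick}) to $\Gamma^\otimes B$. Begin with $j=0$. By the arithmetic-geometric means inequality, $W^{\otimes r}$ is at most the average, over the $r$ indices, of $W^r$ acting on one index. Let $\mathbf B$ be a flattening of $B$ with a single row index. Then $|\mathbf B\mathbf B^t|\le C|B|$, and
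$$ \Tr(W^r\mathbf B\mathbf B^t)\le C|W^r||B|\le Cnw^r(|B|^2/n)^{1/2}. $$
Since $n(k/n)^r\le\Delta$ and $|B|^2\le Cn$, this term is as required.

For $j\ge1$ we use $|W|^2\le nw^2$ and $\|W\|\le n^{1/100}w$. By tameness and Cauchy-Schwarz,
$$ |\Tr_\pi\Gamma^\otimes B|^2\le C\|W\|^{r-2j}|W|^{2j}\min\{1,|B|^2\}\le Cn^{j+1/25+1/4}\,w^r(|B|^2/n)^{1/4}. $$
This is sufficient whenever $(k/n)^{r-j}\le\Delta/\sqrt n$. That inequality holds when $r-j\ge3$, because $\Delta\ge k^3/n^{5/2}$. It also holds when $r-j=2$ and $k>n^{3/4}$. The only remaining case is $r=4$, $j=2$, $k\le n^{3/4}$, and it contributes at most $C\Delta\chi$. Finally, $\chi\le Cw^4$ by tameness. \hfill$\square$

\medskip
\emph{Proof of Theorem \ref{thm1}:} By (\ref{trivial}), we may assume that $k\le n/4$ and that $n$ exceeds a large universal constant. Assume for now that $X$ has compact support. Run the localization of Section \ref{sec_stages} independently of $G$. Fix a time $s$ and a realization of the process, and write $\EE_G$ for the expectation over $G$. Set
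$$ A'=\Sigma^{1/2}\hat A\Sigma^{1/2}\le\Sigma,\qquad S=GA'G^t,\qquad H=S^{-1/2}G\Sigma^{1/2}. $$
We may take $Y_s=H\hat X$ and $Q=H\hat A^{1/2}$.

\medskip
{\bf Step 1: the normalization.} We have $\Tr A'\le nw$ and $\det A'\ge w^{-n}$. The product of any subset of the eigenvalues of $A'$ is at most $(ew)^n$, by the first inequality. By the second, at least $n/2$ eigenvalues are no smaller than $cw^{-4}$.

The smallest singular value of a standard gaussian $k\times l$ matrix with $l\ge2k$ is below $\eps\sqrt l$ with probability at most $(C\eps)^{l-k+1}$ (see \cite{cd}). Hence $\EE_G\|S^{-1}\|^q\le C_qw^{4q}$ for any fixed $q$ and large $n$. Now apply Cauchy-Schwarz and the equivalence of moments of gaussian polynomials of bounded degree. For any $\Gamma$ and $B$ that do not depend on $G$, with $B$ having at most six indices, we get
\begin{equation}\label{transfer}
\EE_G|(S^{-1/2}G\Gamma)^\otimes B|^2\le Cw^C\,\EE_G|(G\Gamma)^\otimes B|^2 .
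\end{equation}
Take $\Gamma=\Sigma^{1/2}\hat A^{1/2}$ and $B=B_1,\ldots,B_5$. Lemma \ref{lem_avg} then gives
\begin{equation}\label{beta}
\EE_G\,\beta_s^2\le Cw^C\Delta .
\end{equation}

\medskip
{\bf Step 2: decay.} We claim that
\begin{equation}\label{alpha}
\EE_G\,\alpha_s^2\le Cw^C\Delta\,\eta^{1/4}.
\end{equation}
We use $\eta\le Cw^2$ freely. For $\kappa_m(Y_s)=H^\otimes\hat\kappa_m$ with $m=4,5,6$, apply (\ref{transfer}) and Lemma \ref{lem_avg} with $\Gamma=\Sigma^{1/2}$. Here $|\hat\kappa_m|^2\le n\eta$ and $\chi\le Cn^{-2}|\Sigma|^2|\hat\kappa_4[\Sigma]|^2\le Cw^2\eta$. It remains to treat $\tau=\|\bT\|_4^2$.

Suppose that $k>n^{3/4}$, so that $\chi=0$. By (\ref{schatten}), $\tau\le|Q^\otimes B_1|$, and $|B_1|\le C|\tilde\kappa_3|$ by tameness. At most $2\Tr(I-\hat A)$ eigenvalues of $\hat A$ lie below $1/2$. In an eigenbasis of $\hat A$, split the entries of $\tilde\kappa_3$ according to whether some index corresponds to such an eigenvalue. This gives
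$$ |\tilde\kappa_3|^2\le8|\hat\kappa_3|^2+C\Tr(I-\hat A)\le Cn\eta . $$
The required bound follows from (\ref{transfer}) and Lemma \ref{lem_avg}.

Suppose that $k\le n^{3/4}$, and let $B=\hat\kappa_3\cdot\hat\kappa_3$. Then $|B|^2\le Cn\eta$ and $\tau\le\|H\|^2|H^\otimes B|$. By Chevet's inequality,
$$ \EE_G\|G\Sigma^{1/2}\|\le\sqrt{\Tr\Sigma/n}+\sqrt{k\|\Sigma\|/n}\le2\sqrt w . $$
Gaussian concentration gives the same bound for higher moments, up to constants. The factor $\|H\|^2$ can therefore be absorbed into $Cw^C$, just as in (\ref{transfer}). With $\hat K_i=\hat\kappa_3[e_i]$, each of the three pairings $\langle B,\Sigma\otimes\Sigma\rangle_\pi$ equals either $|\hat\kappa_3[\Sigma]|^2\le n\eta$ or
$$ \sum_i\Tr(\hat K_i\Sigma\hat K_i\Sigma)\le|\Sigma^2|\,\Big|\sum_i\hat K_i^2\Big|\le C|\Sigma^2||\hat\kappa_3|\le Cnw^2\sqrt\eta . $$
Thus $\chi\le Cw^4\eta$, and Lemma \ref{lem_avg} completes the proof of (\ref{alpha}).

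\medskip
{\bf Step 3: conclusion.} By (\ref{beta}), (\ref{alpha}), H\"older's inequality and Lemma \ref{lem_stages},
$$ \EE\,\EE_G[\alpha_s\beta_s]\le C\Delta\,\EE[w^C\eta^{1/8}]\le C\Delta e^{-cs}. $$
Let $s\to\infty$ in Lemma \ref{lem_drift}. The right-hand side there is non-negative, and $\Psi(Y_0)=\Psi(P_EX)$. Hence
$$ \EE\max\{\Psi(P_EX),0\}\le C\Delta . $$
To remove the assumption of compact support, condition $X$ on a large ball and make it isotropic again. As the radius grows, the cumulants converge, and relative entropy is lower semicontinuous. So the last inequality persists, by Fatou's lemma.

The estimates at time $s=0$ do not need compact support, and there $w=1$. By Lemma \ref{lem_lower}(i) and (\ref{alpha}),
$$ \EE\max\{-\Psi(P_EX),0\}\le\EE_G\,\alpha_0^2\le C\Delta . $$
This proves (\ref{main}), and with it (\ref{even}). Finally, (\ref{transfer}) and (\ref{wick}) give
$$ \EE|\kappa_3(P_EX)|^2\le C\left(\frac{k^3}{n^3}|\kappa_3(X)|^2+\frac{k^2}{n^3}|\kappa_3(X)[I]|^2\right)\le C\frac{k^3}{n^2}, $$
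since both squared norms are at most $Cn$ by tameness. As $\Delta\le2k^3/n^2$, we obtain (\ref{general}). \hfill$\square$

\section{Unconditional densities}\label{sec_uncond}

As in \cite{uncond}, we randomize the signs of the coordinates and pass to the Fourier transform. The additional point is that, after grouping the small coefficients, the Fourier transform is negligible at all high frequencies. No smoothing is then needed.

\medskip
\emph{Proof of Theorem \ref{thm2}:} Let $\eps^2=\sum\theta_i^4$, and let $f$ be the density of $\sum\theta_iX_i$. By (\ref{trivial}), we may assume that $\eps$ is small. We may also assume that all $\theta_i$ are positive.

\medskip
{\bf Step 1: grouping.} Partition the coordinates into blocks, and replace each block $I$ by the single variable $\sum_I\theta_iX_i/(\sum_I\theta_i^2)^{1/2}$. The new vector is again isotropic, unconditional and log-concave. Leave the coordinates with $\theta_i\ge\eps$ as singletons. Collect the others greedily into blocks with $\eps^2\le\sum_I\theta_i^2<2\eps^2$, and attach the leftover to any block. We may thus assume that
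$$ \theta_i\ge\eps\ \text{ for all }i,\qquad\sum\theta_i^4\le12\eps^2,\qquad\text{and hence}\qquad\eps^{-2}/12\le n\le\eps^{-2}. $$
Let $s=\sum\theta_i^2X_i^2-1$ and $\rho=\sum\theta_i^4X_i^4$. By (\ref{kls}), $\EE s^2\le C\eps^2$ and $\Var|X|^2\le Cn$. Also $\EE\rho\le C\eps^2$. The moments of a polynomial of bounded degree in a log-concave vector are all equivalent \cite{cw}. Therefore the event
$$ \Omega=\{|s|\le\sqrt\eps,\ \rho\le\eps,\ |X|^2\le4n\} $$
has probability at least $1-C\eps^{40}$. By unconditionality,
$$ \hat f(\xi)=\EE\prod_i\cos(\xi\theta_iX_i)=\EE\,1_\Omega\prod_i\cos(\xi\theta_iX_i)+O(\eps^{40}). $$

\medskip
{\bf Step 2: high frequencies.} For $\omega>0$ and $q\ge1$, summing over periods gives
$$ \int_\RR|\cos\omega x|^qe^{-|x|}dx\le C(1+1/\omega)/\sqrt q . $$
By (\ref{slice}), on $\{|x|^2\le4n\}$ the density of $X$ is at most $C^ne^{-\sum|x_i|}$. Take $q=C'(1+(\xi\eps)^{-2})$ with a large constant $C'$. Then $\EE\,1_\Omega\prod|\cos(\xi\theta_iX_i)|^q\le e^{-n}$. By H\"older's inequality,
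$$ |\hat f(\xi)|\le e^{-n/q}+C\eps^{40}\le e^{-c\min\{n,\xi^2\}}+C\eps^{40}. $$
For $|\xi|\ge\ell:=\log(1/\eps)$, this is at most $C\eps^{40}$. An isotropic log-concave density on the line is unimodal and bounded by $1$, so also $|\hat f(\xi)|\le2/|\xi|$. Hence $\int_{|\xi|\ge\ell}|\hat f|^2\le C\eps^{40}$.

\medskip
{\bf Step 3: low frequencies.} Consider the entire function $g(z)=e^{z^2/2}\,\EE\,1_\Omega\prod\cos(z\theta_iX_i)$. On $\Omega$, for complex $|z|\le\eps^{-1/8}$, we have $|z\theta_iX_i|\le1$ and
$$ e^{z^2/2}\prod_i\cos(z\theta_iX_i)=\exp\big(-z^2s/2+O(|z|^4\rho)\big). $$
Thus $|g|\le C$ on this disc. For $|z|\le1$, the last expression is $1-z^2s/2+O(\rho+s^2)$. Since $\EE s=0$, it follows that $|g-1|\le C\eps^2$ on the unit disc.

By Cauchy's estimates, the $m$-th Taylor coefficient of $g-1$ is at most $C\min\{\eps^2,\eps^{m/8}\}$ in absolute value. The Taylor polynomial of degree $400$ therefore approximates $g$ on $[-\ell,\ell]$ up to $C\eps^{40}$. Let $\vphi$ be the standard gaussian density. By Step 2 and Plancherel's theorem,
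\begin{equation}\label{edge}
f=(1+p)\vphi+u,\qquad\|u\|_{L^2(\RR)}\le C\eps^{20},
\end{equation}
where $p$ is a polynomial of degree at most $400$ with coefficients $O(\eps^2)$.

\medskip
{\bf Step 4: the entropy.} The relative entropy is the integral of $f\log(f/\vphi)-f+\vphi$, which is at most $(f-\vphi)^2/\vphi$. By (\ref{edge}), the set $\{\vphi\ge\eps^{10}\}$ contributes at most
$$ 2\int p^2\vphi+2\eps^{-10}\int u^2\le C\eps^4 . $$
Since $f\le1$, the integrand is also at most $(1+x^2)f+\vphi$. By (\ref{edge}), the set $\{\vphi<\eps^{10},\,|x|\le1/\eps\}$ contributes at most $C\eps^5+C\eps^{-5/2}\|u\|_{L^2}\le C\eps^4$. The set $\{|x|>1/\eps\}$ contributes at most $Ce^{-c/\eps}$, because $f(x)\le Ce^{-c|x|}$. The total is at most $C\eps^4$, as claimed. \hfill$\square$

\end{document}
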